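\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,left=2.3cm,right=2.3cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Symmetric and asymmetric periodic traveling waves]{Symmetric and asymmetric periodic traveling waves for nonlocal dispersive equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We examine which hypotheses force a periodic traveling wave of
\[
u_t+(u^2+Lu)_x=0
\]
to be symmetric, where $L$ is a Fourier multiplier of negative order. Bruell and Pei proved symmetry under a reflection criterion and a restriction on the height of the wave. For all homogeneous symbols and the standard inhomogeneous ones, we remove the height restriction. We then show that the reflection criterion cannot be removed: the Whitham equation, without surface tension, has smooth periodic traveling waves with no axis of symmetry for every large period. They are glued from three different solitary waves of the same speed. To find these, we prove that a bell-shaped solitary wave is determined by the distance of its crest to the greatest height, and that its speed has infinitely many turning points as this distance tends to zero.
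\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the shape of periodic traveling waves of
\begin{equation}\label{eq:evol}
u_t+(u^2+Lu)_x=0,\qquad \widehat{Lu}(t,k)=m(k)\hat u(t,k),
\end{equation}
where the symbol $m$ is real, even and of negative order $r$. The profile of a wave $u=\phi(x-ct)$ solves
\begin{equation}\label{eq:steady}
-c\phi+L\phi+\phi^2=B
\end{equation}
for a constant $B$. We call $\phi$ \emph{symmetric} if it is even about some point. The principal example is the Whitham equation, for which $m(\xi)=\sqrt{\tanh(\xi)/\xi}$.

\medskip

The question of symmetry comes from the water wave problem. The classical theorems for periodic gravity waves, such as \cite{Gar,CE}, assume some monotonicity of the profile. Zufiria \cite{Zuf} found asymmetric gravity waves numerically in a weakly nonlinear model, and Baesens and MacKay \cite{BM} discussed such waves from the viewpoint of dynamical systems. Rigorous constructions of asymmetric periodic waves are recent. M{\ae}hlen and Svensson Seth \cite{MS} obtained them for the capillary-gravity Whitham equation from a resonance of two modes, which requires a non-monotone symbol. Wang, Yan and Zhou \cite{WYZ} obtained them for the Euler equations by placing concentrated vortices in the fluid. Neither mechanism is present in the Whitham equation. Its solitary waves with $c>1$ and $\phi<\frac c2$ are in fact all symmetric \cite{BEP}; see \cite{Pei} for a related result that covers highest waves.

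\medskip

For periodic solutions of \eqref{eq:steady}, the closest earlier work is that of Bruell and Pei \cite{BP}. They introduced the following condition, in the form with strict inequality for every $x$.
\begin{description}
\item[Reflection criterion] There is $\lambda_*\in\R$ such that the $2\pi$-periodic function $\phi$ satisfies
\[
\phi(\lambda_*+x)\ge\phi(\lambda_*-x)\qquad\text{for all } x\in(0,\pi),
\]
with strict inequality for at least one $x$.
\end{description}
They consider symbols of order $r<0$ in one of two classes:
\begin{itemize}
\item[(S)] $m\in S^r(\Z)$, $m(1)>0$, and the sequence $(m(\sqrt k))_{k\ge0}$ is completely monotone;
\item[(H)] $m(k)=\alpha|k|^r$ for $k\neq0$, where $\alpha>0$, and $m(0)=0$.
\end{itemize}
Their theorem states that a continuous solution satisfying the criterion is symmetric with one crest per period, provided that $\phi\le\frac c2$ and that equality holds at most once per period. We ask whether each of the two hypotheses on $\phi$ is needed. The height restriction turns out to be superfluous, whereas the criterion is not. We use two further conditions on the symbol.
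\begin{itemize}
\item[(R)] Either $r<-\frac12$, or $m(k)=\alpha|k|^r+O(|k|^{r-2})$ as $|k|\to\infty$, with $\alpha>0$.
\item[(W)] $m(\xi)=O(|\xi|^r)$ for some $r<0$, and there is a probability measure $\nu$ on some interval $[t_0,\infty)$, $t_0>0$, such that
\[
m(\xi)=\int\frac{t^2}{t^2+\xi^2}\,d\nu(t),\qquad \xi\in\R .
\]
The kernel $K(x)=\int\frac t2e^{-t|x|}\,d\nu(t)$ is unbounded, and $xK(x)$ is nondecreasing on some interval $(0,x_0)$.
\end{itemize}
Condition (R) holds for every example in \cite{BP}: the symbols in (H), the Whitham symbol, and $(1+\xi^2)^{r/2}$ with $r<0$. Condition (W) holds for the Whitham symbol and for $(1+\xi^2)^{r/2}$ with $-1\le r<0$.

\begin{mainthm}\leavevmode
\begin{itemize}
\item[(I)] Let $m$ satisfy \emph{(S)} or \emph{(H)}, together with \emph{(R)}. A continuous $2\pi$-periodic solution $\phi$ of \eqref{eq:steady} satisfies the reflection criterion if and only if, after a translation, it is even and strictly increasing on $(-\pi,0)$. In that case $\phi\le\frac c2$, $\phi$ is smooth on $(0,2\pi)$, and $\phi'>0$ on $(-\pi,0)$.
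\item[(II)] Let $m$ satisfy \emph{(W)}; for instance, let $m$ be the Whitham symbol. There is a nonempty open interval of speeds $c>1$ such that, for each of these speeds and every sufficiently large $P$, equation \eqref{eq:steady} with $B=0$ has a smooth solution of minimal period $P$ which satisfies $0<\phi<\frac c2$ and is \emph{not symmetric}. The number of such solutions, up to translation and reflection, tends to infinity with $P$.
\end{itemize}
\end{mainthm}

After rescaling, the waves in (II) are $2\pi$-periodic solutions for the symbol $m(2\pi k/P)$, which belongs to (S). Hence the theorem of \cite{BP} is false without the reflection criterion, even for smooth waves of the Whitham equation. The simplest of our examples has three main crests per period, all of different heights. Unboundedness of $K$ cannot be omitted from (W): for $m=(1+\xi^2)^{-1}$, a solution with $\phi<\frac c2$ obeys a reversible second-order ordinary differential equation and is even about each critical point.

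Two questions are not settled here. We do not know whether asymmetric waves exist for homogeneous symbols or for short periods. For symbols in (S) that violate (R), we have nothing to add to \cite{BP}.

\medskip

Part (I) is proved by moving planes. The new ingredient is a boundary point lemma that needs no differentiability and shows that the plane never meets a point where $\phi=\frac c2$.

Part (II) rests on a description of the bell-shaped solitary waves (Theorem \ref{thm:sol}). For the Whitham equation, such waves were constructed up to the greatest height in \cite{TWW,ENW}, and turning points of the speed have been observed numerically on periodic branches \cite{Car}. We prove that there is exactly one wave for each value of $h=\frac c2-\phi(0)\in[0,\frac12)$, so that in particular the highest one is unique, and that the speed has infinitely many turning points as $h\to0$. Several ideas are borrowed from other settings. Uniqueness follows from a monotone Hamiltonian of the kind used for the fractional Laplacian by Cabr\'e and Sire \cite{CS} and by Frank, Lenzmann and Silvestre \cite{FLS}. The use of an unbounded Morse index near the highest wave goes back to Plotnikov \cite{Plo} for water waves; see also \cite{BDT}. We estimate the index by testing with multiples of $\phi'$, in the spirit of \cite{CC}. The gluing is a variational Lyapunov--Schmidt reduction as in \cite{FW,GW}.

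\medskip

Section \ref{S:op} collects the properties of $L$, and Section \ref{S:sym} proves part (I). Section \ref{S:sol} treats solitary waves, and Section \ref{S:asym} proves part (II).

\section{The nonlocal operator and its kernel}\label{S:op}

We write $f\lesssim g$ if $f\le Cg$ for a constant $C$, and we set $s=-r>0$ and $\T=\R/2\pi\Z$. The class $S^r(\Z)$ consists of the symbols whose $n$-th differences are $O((1+|k|)^{r-n})$ for every $n\geq 0$. A sequence is completely monotone if its $n$-th differences, multiplied by $(-1)^n$, are nonnegative for every $n\ge0$.

It is convenient to work with $v=\frac c2-\phi$. Then \eqref{eq:steady} becomes
\begin{equation}\label{eq:v}
v^2=Lv+b
\end{equation}
for a constant $b$. If $L$ is convolution with an even kernel $K$, we put
\[
G(x,y)=K(x-y)-K(x+y).
\]

\subsection{The periodic kernel}
We recall the following from \cite[Proposition 2.2, Theorem 2.5 and its proof]{BP}.

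\begin{lem}\label{lem:K}
Under \emph{(S)} or \emph{(H)}, $L$ is convolution on $\T$ with an even function $K\in L^1(\T)$, which is smooth on $(0,2\pi)$ and satisfies $K'<0$ on $(0,\pi)$. Moreover, $L$ maps $L^\infty(\T)$ to the Zygmund space $\mathcal C^s(\T)$, and $\mathcal C^\sigma(\T)$ to $\mathcal C^{\sigma+s}(\T)$ for $\sigma>0$.
\end{lem}

The strict sign of $K'$ reflects that, up to a constant, $K$ is a positive superposition of periodic heat kernels. It gives $G>0$ on $(0,\pi)^2$, and for odd $w$ we have $Lw(x)=\int_0^\pi G(x,y)w(y)\,dy$.

For $0<s<1$, the series $\sum_{k\ge1}k^{-s}\cos kx$ equals $\Gamma(1-s)\sin(\frac{\pi s}2)|x|^{s-1}$ plus a function analytic on $(-2\pi,2\pi)$. Thus, if $s\le\frac12$ and (R) holds,
\begin{equation}\label{eq:Ksing}
K(x)=\kappa|x|^{s-1}+K_{\rm reg}(x),\qquad \kappa>0,\quad K_{\rm reg}\in C^1((-2\pi,2\pi)).
\end{equation}

\subsection{The kernel on the line}
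Under (W), $L$ acts on bounded functions on $\R$, periodic or not, by convolution with the kernel $K$ from (W). This kernel is even and positive, has integral one, decays exponentially, and is smooth, convex and strictly decreasing on $(0,\infty)$. In particular,
\begin{equation}\label{eq:xK}
|x|K(x)\le\tfrac12 .
\end{equation}
We have $G>0$ on $(0,\infty)^2$, and $Lw(x)=\int_0^\infty G(x,y)w(y)\,dy$ for odd $w$. Differentiation under the integral gives $|m^{(n)}(\xi)|\le C_n(t_0+|\xi|)^{-n}m(\xi)$. So $L$ gains $s$ derivatives in Sobolev and Zygmund spaces, and $m(2\pi k/P)$ satisfies (S) for every $P>0$.

For the Whitham symbol, it is shown in \cite[Section 2]{EW} that $m(\sqrt{\cdot})$ is a Stieltjes function and that $K(x)-(2\pi|x|)^{-1/2}$ is real analytic. Since $m$ is analytic in the strip $|\operatorname{Im}\xi|<\frac\pi2$, condition (W) holds with $t_0=\frac\pi2$. For $m=(1+\xi^2)^{-s/2}$ with $0<s\le1$, one has
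\[
K(x)=\frac{\sin(\pi s/2)}{\pi}\int_1^\infty e^{-t|x|}(t^2-1)^{-s/2}\,dt .
\]
This kernel is unbounded and $xK'(x)/K(x)\to s-1>-1$ as $x\to0$, so (W) holds again.

\section{Symmetry of traveling waves}\label{S:sym}

In this section $m$ is as in part (I), and $\phi$ is a continuous $2\pi$-periodic solution of \eqref{eq:steady}. No sign is assumed for $v$.

\subsection{Regularity}

\begin{lem}\label{lem:reg}
The function $v$ is smooth on every open interval on which it is positive. If $s>\frac12$, then $v^2\in C^1(\T)$. If $s\le\frac12$, then $v\in C^\sigma(\T)$ for every $\sigma<s$.
\end{lem}

\begin{proof}
Where $v>0$ we have $v=\sqrt{b+Lv}$. Since $K$ is smooth away from the origin, $L$ also gains $s$ derivatives locally, and the first claim follows by iteration.

If $v^2\in C^\sigma$ with $0<\sigma<1$, then $v\in C^{\sigma/2}$. Indeed, $|v(x)-v(y)|^2\le|v(x)^2-v(y)^2|$ when $v(x)v(y)\ge0$, and otherwise $v$ has a zero between $x$ and $y$. By \eqref{eq:v}, it follows that $v^2\in\mathcal C^{\sigma/2+s}$. We start from $v^2\in\mathcal C^s$ and iterate. As the map $\sigma\mapsto\frac\sigma2+s$ has the attracting fixed point $2s$, both remaining claims follow.
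\end{proof}

\subsection{Touching and boundary point lemmas}
For $\lambda\in\R$, set
\[
w_\lambda(x)=\phi(\lambda+x)-\phi(\lambda-x),\qquad a_\lambda(x)=v(\lambda+x)+v(\lambda-x).
\]
Then \eqref{eq:v} gives
\begin{equation}\label{eq:w}
a_\lambda w_\lambda=v(\lambda-\cdot)^2-v(\lambda+\cdot)^2=Lw_\lambda .
\end{equation}
Let $\Lambda$ be the set of all $\lambda$ such that $w_\lambda\ge0$ on $(0,\pi)$ and $w_\lambda\not\equiv0$. The reflection criterion says that $\Lambda\neq\emptyset$. The next lemma is a variant of \cite[Lemma 3.4]{BP}.

\begin{lem}[Touching lemma]\label{lem:touch}
If $\lambda\in\Lambda$, then on $(0,\pi)$ we have
\[
a_\lambda(x)>0,\qquad a_\lambda(x)w_\lambda(x)\gtrsim\sin x,\qquad w_\lambda(x)\gtrsim\sin x .
\]
\end{lem}

\begin{proof}
The function $Lw_\lambda$ is continuous, and it is positive on $(0,\pi)$. By Fatou's lemma,
\[
\liminf_{x\downarrow0}\frac{Lw_\lambda(x)}x\ge-2\int_0^\pi K'(y)w_\lambda(y)\,dy>0 ,
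\]
and the same argument applies at $\pi$. Hence $Lw_\lambda\gtrsim\sin x$. Now use \eqref{eq:w} and the boundedness of $a_\lambda$.
\end{proof}

\begin{lem}[Boundary point lemma]\label{lem:bdry}
If $\lambda\in\Lambda$, then $v(\lambda)>0$ and $v(\lambda+\pi)>0$.
\end{lem}

\begin{proof}
The solution $\phi(\lambda+\pi-\cdot)$ satisfies the criterion at $0$, so it suffices to treat $v(\lambda)$. We may take $\lambda=0$, and we write $a=a_0$, $w=w_0$. Lemma \ref{lem:touch} gives $v(0)\ge0$. Suppose that $v(0)=0$.

If $s>\frac12$, then $v^2\in C^1$ has a minimum at $0$. Hence $a(x)w(x)=o(x)$ by \eqref{eq:w}, contrary to Lemma \ref{lem:touch}.

Let $s\le\frac12$. Dividing $v$ and $L$ by $\kappa$, we may assume that $\kappa=1$ in \eqref{eq:Ksing}. Put
\[
Y(x)=\frac{a(x)}{x^s},\qquad \langle f\rangle_\e=\e\int_0^1f(x)x^{\e-1}\,dx .
\]
The bracket is an average with respect to a probability measure. Since $0\le a(x)\lesssim x^\sigma$ for all $\sigma<s$, the averages of $Y$ and $Y^2$ are finite. We derive incompatible upper and lower bounds for $\langle Y\rangle_\e$ as $\e\to0$.

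\emph{Step 1: the upper bound.} By \eqref{eq:v} and $v(0)=0$, for $0<x<1$,
\begin{equation}\label{eq:even}
\tfrac12a(x)^2\le v(x)^2+v(-x)^2=La(x)-La(0)=\int_0^1k(x,y)a(y)\,dy+\varrho(x),
\end{equation}
where $k(x,y)=|x-y|^{s-1}+(x+y)^{s-1}-2y^{s-1}$. The remainder $\varrho$ contains $K_{\rm reg}$ and the integral over $1<y<\pi$. It is bounded, and it is $o(x)$ at the origin.

Multiply \eqref{eq:even} by $\e x^{\e-1-2s}$, with $\e<s$, and integrate over $(0,1)$. The contribution of $\varrho$ tends to zero because $2s\le1$. In the double integral, extending the range of $x$ to $(0,\infty)$ costs $O(\e)$, since $\int_0^1|k(x,y)|\,dy$ is bounded for $x\ge1$. By homogeneity,
\[
\int_0^\infty k(x,y)x^{\e-1-2s}\,dx=\gamma_\e y^{\e-1-s},\qquad \gamma_\e=\int_0^\infty k(x,1)x^{\e-1-2s}\,dx .
\]
These integrals converge absolutely, and the bound on $a$ justifies Fubini's theorem. We obtain
\[
\tfrac12\langle Y\rangle_\e^2\le\tfrac12\langle Y^2\rangle_\e\le\gamma_\e\langle Y\rangle_\e+o(1).
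\]
In terms of the analytically continued beta function, $\gamma_0=\beta(s,s+1)+\beta(s,-2s)+\beta(s+1,-2s)$ for $s<\frac12$, and the last two terms cancel. Thus $\gamma_0=\Gamma(s)^2/(2\Gamma(2s))$, also for $s=\frac12$ by continuity. (This constant governs the cusp of a highest wave \cite{EMV,Lien}.) Strict log-convexity of $\Gamma$ now gives
\begin{equation}\label{eq:upper}
\limsup_{\e\to0}\,\langle Y\rangle_\e\le2\gamma_0=\frac2s\,\frac{\Gamma(1+s)^2}{\Gamma(1+2s)}<\frac2s .
\end{equation}

\emph{Step 2: the lower bound.} Let $g(z)=|1-z|^{s-1}-(1+z)^{s-1}$ for $z>0$. Then $g>0$ and $\int_0^\infty g=\frac2s$. Fix $\rho>1$. Since $g(1/z)=z^{1-s}g(z)$,
\begin{equation}\label{eq:drift}
\int_{1/\rho}^\rho g(z)\log z\,dz=\int_1^\rho g(z)(1-z^{-1-s})\log z\,dz\ge0 .
\end{equation}
By \eqref{eq:Ksing}, $xG(x,xz)=x^sg(z)+O(x^2)$ for $z\in[1/\rho,\rho]$. Let $\ell=\log w$. From \eqref{eq:w} and the inequality $t\ge1+\log t$, we find $x_1\in(0,1/\rho)$ such that, for $0<x<x_1$,
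\[
Y(x)\ge(1-\rho^{-1})\int_{1/\rho}^\rho g(z)\frac{w(xz)}{w(x)}\,dz\ge(1-\rho^{-1})\int_{1/\rho}^\rho g(z)\bigl(1+\ell(xz)-\ell(x)\bigr)\,dz .
\]
Since $x\lesssim w(x)\lesssim1$ on $(0,1)$, the numbers $\theta_\e=-\e\langle\ell\rangle_\e$ satisfy $-C\e\le\theta_\e\le C$. A change of variables gives, uniformly for $z\in[1/\rho,\rho]$,
\[
\e\int_0^{x_1}\bigl(\ell(xz)-\ell(x)\bigr)x^{\e-1}\,dx=(z^{-\e}-1)\langle\ell\rangle_\e+O(\e)=\theta_\e\log z+O(\e).
\]
With \eqref{eq:drift}, this yields $\liminf_{\e\to0}\langle Y\rangle_\e\ge(1-\rho^{-1})\int_{1/\rho}^\rho g$. Letting $\rho\to\infty$ contradicts \eqref{eq:upper}.
\end{proof}

\subsection{Moving planes}

\begin{proof}[Proof of the Main Theorem, part \emph{(I)}]
If $\phi$ is even and strictly increasing on $(-\pi,0)$, the criterion holds with $\lambda_*=-\frac\pi2$. Conversely, let $\lambda_*\in\Lambda$.

We show that $\Lambda$ is open, by a narrow region argument as in \cite{BN}. Let $\lambda_0\in\Lambda$. By Lemmas \ref{lem:touch} and \ref{lem:bdry}, $a_{\lambda_0}\ge2\mu$ on $[0,\pi]$ for some $\mu>0$. Since $K\in L^1$, there is $\delta>0$ such that $S=(0,\delta)\cup(\pi-\delta,\pi)$ satisfies $\sup_x\int_SG(x,y)\,dy<\mu$. For $\lambda$ near $\lambda_0$, we have $a_\lambda\ge\mu$ on $[0,\pi]$ and $w_\lambda>0$ on $[\delta,\pi-\delta]$. If $w_\lambda$ had a negative minimum $-M$ on $[0,\pi]$, attained at $x$, then \eqref{eq:w} would give
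\[
\mu M\le-Lw_\lambda(x)\le M\int_SG(x,y)\,dy<\mu M .
\]
Hence $\lambda\in\Lambda$.

Let $(\lambda_1,\lambda_2)$ be the component of $\Lambda$ containing $\lambda_*$. Because $w_{\lambda+\pi}(x)=-w_\lambda(\pi-x)$, its length is at most $\pi$. At either endpoint $w_{\lambda_i}\ge0$ on $(0,\pi)$, while $\lambda_i\notin\Lambda$. So $\phi$ is even about both $\lambda_1$ and $\lambda_2$, and has period $2(\lambda_2-\lambda_1)$. Then $w_{\lambda_*}(\lambda_2-\lambda_1)=0$, and Lemma \ref{lem:touch} forces $\lambda_2-\lambda_1=\pi$.

Translate so that $\lambda_2=0$. For $\lambda\in(-\pi,0)$ we have $v(\lambda)>0$. Hence $\phi$ is smooth near $\lambda$, and $2\phi'(\lambda)=w_\lambda'(0)>0$ by Lemma \ref{lem:touch}. Consequently $v\ge0$ everywhere and $v>0$ on $(0,2\pi)$, where $\phi$ is therefore smooth.
\end{proof}

\section{Solitary waves near the greatest height}\label{S:sol}

From now on $m$ satisfies (W), and $K$ is the kernel on the line. A \emph{bell-shaped solitary wave with gap $h\ge0$} is a pair $(c,\phi)$, where $\phi\not\equiv0$ is continuous, even, nonincreasing on $[0,\infty)$, tends to zero at infinity, and satisfies
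\begin{equation}\label{eq:sol}
c\phi-\phi^2=L\phi,\qquad \tfrac c2-\phi(0)=h .
\end{equation}
The linearization at such a wave is $A=c-2\phi-L=2v-L$. A dot denotes $\partial_h$, and a subscript $e$ denotes a space of even functions.

\begin{thm}\label{thm:sol}
For each $h\in[0,\frac12)$ there is exactly one bell-shaped solitary wave $(c_h,\phi_h)$ with gap $h$, and there is none for $h\ge\frac12$. The map $h\mapsto(c_h,\phi_h)$ is analytic from $(0,\frac12)$ to $\R\times H^2(\R)$, and $\dot c_h$ changes sign infinitely often as $h\to0$. If $\dot c_h\neq0$, the kernel of $A_h$ in $L^2(\R)$ is spanned by $\phi_h'$.
\end{thm}

\subsection{Existence and uniqueness}

\begin{lem}\label{lem:apriori}
Let $(c,\phi)$ be a bell-shaped solitary wave with gap $h$. Then $0<\phi\le1$, $1<c<2$, $h<\frac12$, and $(c-1)\int\phi=\int\phi^2<\infty$. On $(0,\infty)$ the function $v$ is smooth and strictly increasing, and
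\begin{equation}\label{eq:stab}
\langle Lf,f\rangle\le\int_\R2vf^2\qquad\text{for all odd, compactly supported } f\in L^2(\R).
\end{equation}
If $h>0$, then $\phi\in H^k\cap W^{k,1}$ for all $k$, we have $v'>0$ on $(0,\infty)$, and the odd solutions of $Af=0$ in $L^2$ are the multiples of $\phi'$.
\end{lem}

\begin{proof}
Since $L\phi>0$, we have $\phi>0$. Also $\phi(0)^2\le(c-\phi(0))\phi(0)=L\phi(0)\le\phi(0)$, so $\phi\le1$. As $\phi$ tends to zero and $\int|y|K(y)\,dy<\infty$,
\[
\int_{-R}^R(c-1-\phi)\phi=\int_{-R}^R(L\phi-\phi)\to0\qquad\text{as }R\to\infty .
\]
This forces $c>1$, then $\phi\in L^1$, and then $(c-1)\int\phi=\int\phi^2$. It follows that $c-1<\phi(0)$, whence $c<2$ and $h<\frac12$.

For $\tau>0$, the odd function $z=v(\cdot+\tau)-v(\cdot-\tau)$ is nonnegative and nontrivial on $(0,\infty)$. There it satisfies
\[
\bigl(v(\cdot+\tau)+v(\cdot-\tau)\bigr)z=Lz>0 .
\]
So $v$ is strictly increasing, hence positive and, as in Lemma \ref{lem:reg}, smooth on $(0,\infty)$. Multiply the inequality
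\begin{equation}\label{eq:schur}
2f(x)f(y)\le f(x)^2\frac{z(y)}{z(x)}+f(y)^2\frac{z(x)}{z(y)}
\end{equation}
by $G$, integrate over $(0,\infty)^2$, and let $\tau\to0$. This gives \eqref{eq:stab}.

Let $h>0$. Then $\phi=\frac c2-\sqrt{c^2/4-L\phi}$, and the radicand is at least $h^2$. By iteration $\phi\in H^k$ for all $k$, with bounds depending only on $\|\phi\|_{L^2}$ and a lower bound for $h$. Since $c-L$ is invertible on $L^1$ and $\phi=(c-L)^{-1}\phi^2$, also $\phi\in W^{k,1}$. Finally, $p=v'$ solves $2vp=Lp$, so $p>0$ on $(0,\infty)$. For odd $f\in L^2$, this equation gives
\begin{equation}\label{eq:ground}
\langle Af,f\rangle=\iint_{(0,\infty)^2}G(x,y)\Bigl(\frac{f(x)}{p(x)}-\frac{f(y)}{p(y)}\Bigr)^2p(x)p(y)\,dx\,dy ,
\end{equation}
which vanishes only if $f$ is a multiple of $p$.
\end{proof}

\begin{lem}\label{lem:ham}
Let $a$ and $w$ be even, bounded and continuous on $\R$, of class $C^1$ on $(0,\infty)$, and have limits at infinity. Suppose that $a$ is strictly increasing on $(0,\infty)$, that $a(\infty)>1$, and that $aw-Lw$ is constant. If $w(0)=0$, then $w\equiv0$.
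\end{lem}

\begin{proof}
Let $\psi_t=\frac t2e^{-t|\cdot|}*w$. Then $\psi_t-t^{-2}\psi_t''=w$ and $Lw=\int\psi_t\,d\nu(t)$. Both $|\psi_t|$ and $|\psi_t'|/t$ are bounded by $\|w\|_\infty$, so the function
\[
H=\int\bigl(\psi_t^2-t^{-2}(\psi_t')^2\bigr)\,d\nu(t)-aw^2
\]
is continuous. On compact subsets of $(0,\infty)$, the derivatives $\psi_t'$ are bounded uniformly in $t$, because $w$ is $C^1$ there. We may therefore differentiate under the integral, and we find
\[
H'=2w(Lw)'-(aw^2)'=2w(aw)'-(aw^2)'=a'w^2\ge0 .
\]
Since $\psi_t'(0)=0$ and $w(0)=0$, we have $H(0)\ge0$. On the other hand, $H(\infty)=(1-a(\infty))w(\infty)^2\le0$. Thus $a'w^2\equiv0$. As $a'>0$ on a dense subset of $(0,\infty)$, we get $w\equiv0$.
\end{proof}

\begin{prop}\label{prop:exist}
For each $h\in[0,\frac12)$ there is exactly one bell-shaped solitary wave with gap $h$. The map $h\mapsto(c_h,\phi_h)$ is continuous from $[0,\frac12)$ to $\R\times L^\infty$, and from $(0,\frac12)$ to $\R\times H^k$ for every $k$.
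\end{prop}

\begin{proof}
\emph{Uniqueness.} Given two waves with the same gap, apply Lemma \ref{lem:ham} to $w=v_1-v_2$ and $a=v_1+v_2$. By \eqref{eq:v}, $aw-Lw$ is constant, and $a(\infty)=\frac12(c_1+c_2)>1$. Hence $v_1=v_2$, and the limits at infinity give $c_1=c_2$.

\emph{A truncated problem.} Let $0<h<\frac12$ and $R>0$. Consider the convex set of even continuous functions $\phi\colon[-R,R]\to[0,2]$ that are nonincreasing on $[0,R]$, extended by zero to $\R$. For such $\phi$, the function $L\phi$ is even and nonincreasing on $[0,\infty)$. Define
\[
c(\phi)=2\sqrt{h^2+L\phi(0)},\qquad T\phi=\tfrac12c(\phi)-\sqrt{\tfrac14c(\phi)^2-L\phi}\quad\text{on }[-R,R].
\]
Then $0\le T\phi\le\sqrt2$, and the functions $T\phi$ are equicontinuous. By Schauder's theorem, $\phi\mapsto T\phi+\e$ has a fixed point for $0<\e<\frac12$. It satisfies $\phi>0$ and $c\phi\ge L\phi$ on $[-R,R]$. Inequality \eqref{eq:schur} with $z=\phi$ then shows that $c\ge\langle Lf,f\rangle/\|f\|_{L^2}^2$ for all $f$ supported in $[-R,R]$. Hence $c\ge1-o(1)$ as $R\to\infty$, uniformly in $\e$.

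Letting $\e\to0$ along a subsequence, we obtain $(c^R,\phi^R)$ solving \eqref{eq:sol} on $[-R,R]$, with $\liminf_{R\to\infty}c^R\ge1$. For large $R$ this solution is nontrivial, because $h<\frac12$. The proof of \eqref{eq:stab} applies to it when $f$ is supported in $(-R,R)$.

\emph{Compactness.} Take either a sequence of these truncated solutions with $R\to\infty$, or a sequence of bell-shaped solitary waves whose gaps tend to $h\in[0,\frac12)$. In both cases the formula $\phi=\frac c2-\sqrt{c^2/4-L\phi}$ gives equicontinuity on compact sets. A subsequence converges locally uniformly to an even solution $(c,\phi)$ of \eqref{eq:sol} on $\R$. It is nonnegative and nonincreasing on $[0,\infty)$, and it satisfies \eqref{eq:stab} and $c\ge1$. In particular $\phi(0)=\frac c2-h>0$.

The limit $\ell=\phi(\infty)$ equals $0$ or $c-1$. Applying \eqref{eq:stab} to wide dilates of a fixed odd function gives $c-2\ell\ge1$, and so $\ell=0$. Thus the limit is a bell-shaped solitary wave with gap $h$. By monotonicity, the convergence is uniform.

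This proves existence, first for $h>0$ and then for $h=0$. Together with uniqueness, it proves continuity in $\R\times L^\infty$. The identity $(c-1)\int\phi=\int\phi^2$ gives
\[
\frac{c-1}2\int\phi\le\int_{\{\phi>(c-1)/2\}}\phi^2 ,
\]
so $\|\phi_h\|_{L^1}$ is locally bounded. Hence $h\mapsto\phi_h$ is continuous in $L^2$. For $h>0$, continuity in $H^k$ follows by interpolation with the bounds in the proof of Lemma \ref{lem:apriori}.
\end{proof}

For $h>0$, the operator $A_h$ differs from $\sqrt{2v}\,(1-c^{-1}L)\sqrt{2v}$ by a compact operator, since $2v-c$ decays and $L$ is smoothing. The latter operator is positive definite on $L^2$ and invertible on each $H^k$. So $A_h$ is Fredholm of index zero, and on $L^2_e$ it has a finite number $n(h)$ of negative eigenvalues, counted with multiplicity. Its eigenfunctions with eigenvalue zero lie in every $H^k$.

\begin{prop}\label{prop:branch}
The map $h\mapsto(c_h,\phi_h)$ is analytic from $(0,\frac12)$ to $\R\times H^2_e$. If $\dot c_h\neq0$, then $A_h$ is injective on $L^2_e$. If $\dot c_h=0$, its kernel in $L^2_e$ is spanned by $\dot\phi_h$, and $\langle\dot\phi_h,\phi_h\rangle\neq0$.
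\end{prop}

\begin{proof}
Let $F(c,\phi)=(c\phi-\phi^2-L\phi,\frac c2-\phi(0))$, an analytic map from $\R\times H^2_e$ to $H^2_e\times\R$. Its derivative at $(c_h,\phi_h)$,
\[
DF(\gamma,f)=\bigl(Af+\gamma\phi,\tfrac\gamma2-f(0)\bigr),
\]
is Fredholm of index zero. If $DF(\gamma,f)=0$, then $w=\frac\gamma2-f$ satisfies $w(0)=0$ and $2vw-Lw=\frac\gamma2(c-1)$. Lemma \ref{lem:ham} gives $w\equiv0$, so $\gamma=0$ and $f=0$. Thus $DF$ is invertible. The implicit function theorem and Proposition \ref{prop:exist} give analyticity, together with $DF(\dot c,\dot\phi)=(0,1)$. In particular,
\begin{equation}\label{eq:dot}
A_h\dot\phi_h=-\dot c_h\phi_h .
\end{equation}
If $f\in L^2_e$ and $Af=0$, then $DF(0,f)=(0,-f(0))$, and therefore $(0,f)=-f(0)(\dot c,\dot\phi)$. With \eqref{eq:dot}, this proves the statements on the kernel. Finally, if a nonzero element of the kernel were orthogonal to $\phi$, it would be orthogonal to every function $Af+\gamma\phi$. This contradicts the surjectivity of $DF$.
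\end{proof}

\subsection{The Morse index and turning points}

\begin{lem}\label{lem:index}
We have $n(h)\to\infty$ as $h\to0$.
\end{lem}

\begin{proof}
Let $X$ be the space of bounded Lipschitz functions $\eta$ on $[0,\infty)$ with $\eta(0)=0$. For $0\le h<\frac12$ and $\eta\in X$, define
\[
q_h(\eta)=\iint_{(0,\infty)^2}\Bigl[G(x,y)\bigl(\eta(x)-\eta(y)\bigr)^2-4K(x+y)\eta(x)\eta(y)\Bigr]\,dv_h(x)\,dv_h(y).
\]
Let $h>0$, and let $f$ be the even function equal to $\eta v_h'$ on $(0,\infty)$. On even functions $L$ has the kernel $G(x,y)+2K(x+y)$, so \eqref{eq:ground} gives $\langle A_hf,f\rangle=q_h(\eta)$.

By \eqref{eq:xK}, the integrand is bounded and extends continuously to $[0,\infty)^2$. Since $v_h\to v_0$ uniformly, the finite measures $dv_h$ converge weakly to $dv_0$, and $q_h(\eta)\to q_0(\eta)$. It therefore suffices to find subspaces of $X$ of arbitrarily large dimension on which $q_0$ is negative definite. Write $q=q_0$ and $v=v_0$.

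\emph{Step 1: a divergent integral.} Test \eqref{eq:stab} with the odd function that equals $1$ on $(\frac x2,x)$ and vanishes elsewhere on $(0,\infty)$. This gives $v(x)\ge\frac x4(K(\frac x2)-K(x))$. Since $v(0)=0$ and $K$ is unbounded,
\begin{equation}\label{eq:div}
\int_0^\infty\frac{dv(y)}y=\int_0^\infty\frac{v(x)}{x^2}\,dx\ge\frac14\int_0^\infty\frac{K(x/2)-K(x)}x\,dx=\infty .
\end{equation}

\emph{Step 2: test functions at small scales.} Let $\eta_\e(x)=\min(x/\e,\e/x)$ and $I_\e=\int\eta_\e\,dv$. By \eqref{eq:div} and monotone convergence, $I_\e/\e\to\infty$ as $\e\to0$. We claim that
\begin{equation}\label{eq:neg}
q(\eta_\e)/I_\e^2\to-\infty\qquad\text{as }\e\to0 .
\end{equation}
Fix $\delta<x_0/4$ and let $\e<\delta$. By symmetry, consider $0<y<x$. If $x\le2\delta$, the monotonicity of $tK(t)$ gives $G(x,y)\le\frac{2y}{x-y}K(x+y)$. Moreover $\eta_\e(x)/\eta_\e(y)\in[y/x,x/y]$, so that
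\[
\bigl(\eta_\e(x)-\eta_\e(y)\bigr)^2\le\frac{(x-y)^2}{xy}\,\eta_\e(x)\eta_\e(y).
\]
On $(0,2\delta]^2$ the integrand is therefore at most
\[
-2K(x+y)\eta_\e(x)\eta_\e(y)\le-2K(4\delta)\eta_\e(x)\eta_\e(y).
\]
If $x>2\delta$ and $y\ge\delta$, it is at most $C_\delta\e^2$ by \eqref{eq:xK}. If $x>2\delta$ and $y<\delta$, then $G(x,y)\le C_\delta y$ and $y\eta_\e(y)\le\e$, so it is at most $C_\delta(\e\eta_\e(y)+\e^2)$. Altogether, for small $\e$,
\[
q(\eta_\e)\le-2K(4\delta)(I_\e-C_\delta\e)^2+C_\delta(\e I_\e+\e^2).
\]
Hence $\limsup_{\e\to0}q(\eta_\e)/I_\e^2\le-2K(4\delta)$. Letting $\delta\to0$ proves \eqref{eq:neg}.

\emph{Step 3: induction on the dimension.} The bilinear form of $q$ is
\[
q(\eta,\zeta)=\iint\eta(x)\Bigl[2G(x,y)\bigl(\zeta(x)-\zeta(y)\bigr)-4K(x+y)\zeta(y)\Bigr]\,dv(y)\,dv(x).
\]
By \eqref{eq:xK}, $|q(\eta_\e,\zeta)|\le3\|\zeta'\|_\infty I_\e$. Suppose that $q(\zeta)\le-\mu\|\zeta'\|_\infty^2$ on a finite-dimensional space $V$, with $\mu>0$. By \eqref{eq:neg}, $q(\eta_\e)<-9I_\e^2/\mu$ for small $\e$. Then $q(\zeta+t\eta_\e)<0$ for all $(\zeta,t)\in V\times\R$ other than $(0,0)$. So $q$ is negative definite on a space of dimension $\dim V+1$.
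\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sol}]
By Lemma \ref{lem:apriori} and Propositions \ref{prop:exist} and \ref{prop:branch}, only the claim on sign changes remains. The operators $A_h$ depend continuously on $h$ in norm. So $n$ is constant near any point where $\dot c\neq0$.

Let $\dot c_{h_1}=0$. For $h$ near $h_1$, the spectrum of $A_h$ on $L^2_e$ near zero consists of one simple eigenvalue $\lambda(h)$. It has a continuous family of eigenfunctions $f_h$ with $f_{h_1}=\dot\phi_{h_1}$. By \eqref{eq:dot},
\[
\lambda(h)\,\langle f_h,\dot\phi_h\rangle=-\dot c_h\,\langle f_h,\phi_h\rangle ,
\]
and both inner products are nonzero near $h_1$. Thus $\lambda$ is $\dot c$ times a continuous factor without zeros.

If $\dot c$ vanished identically, $n$ would therefore be constant, contrary to Lemma \ref{lem:index}. So the zeros of the analytic function $\dot c$ are isolated. The index $n$ takes the same value on both sides of a zero, unless $\dot c$ changes sign there. By Lemma \ref{lem:index}, the sign changes must accumulate at $h=0$.
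\end{proof}

\begin{cor}\label{cor:three}
There is a nonempty open interval of speeds, each of which is attained at three different gaps $h\in(0,\frac12)$ with $\dot c_h\neq0$.
\end{cor}

\begin{proof}
Take four consecutive maximal intervals of monotonicity of $h\mapsto c_h$, with images $I_1,\dots,I_4$. Consecutive images share an endpoint and lie on the same side of it, so one contains the other. If $I_3\subset I_2$, then $I_2\cap I_3\cap I_4$ has nonempty interior. If $I_2\subset I_3$, the same holds for $I_1\cap I_2\cap I_3$. Choose a subinterval that avoids the finitely many critical values involved.
\end{proof}

\section{Asymmetric traveling waves}\label{S:asym}

Fix a speed $c$ as in Corollary \ref{cor:three}, and let $\varphi_1,\varphi_2,\varphi_3$ be the corresponding solitary waves. Their heights $\varphi_i(0)$ are different and less than $\frac c2$. We show that they can be arranged periodically in any order.

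\begin{thm}\label{thm:glue}
Let $N\ge2$, and let $(\sigma_j)_{j\in\Z}$ be an $N$-periodic sequence in $\{1,2,3\}$. For all sufficiently large $P$, there are points $\xi_j$ with $\xi_{j+N}=\xi_j+P$ and a smooth $P$-periodic solution of $c\phi-\phi^2=L\phi$ such that $0<\phi<\frac c2$ and
\[
\min_j(\xi_{j+1}-\xi_j)\to\infty,\qquad \Bigl\|\phi-\sum_{j\in\Z}\varphi_{\sigma_j}(\cdot-\xi_j)\Bigr\|_\infty\to0\qquad\text{as }P\to\infty .
\]
\end{thm}

\subsection{The approximate solution and the linearized problem}
For large $D$ and $P>ND$, let $\Xi$ be the set of all $\xi=(\xi_1,\dots,\xi_N)$ such that $\xi_{j+1}-\xi_j\ge D$ for all $j\in\Z$, where $\xi_{j+N}=\xi_j+P$. Below, $o(1)$ denotes a quantity that tends to zero as $D\to\infty$, uniformly in $P$ and $\xi\in\Xi$. Constants may depend on $N$ and the $\varphi_i$, but not on $D$, $P$ or $\xi$. Unless otherwise indicated, integrals and norms refer to $\T_P=\R/P\Z$, and $\|\cdot\|$ is the norm of $L^2(\T_P)$. Put
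\[
\phi_j=\varphi_{\sigma_j}(\cdot-\xi_j),\qquad \Phi=\sum_{j\in\Z}\phi_j,\qquad E=\sum_{i\neq j}\phi_i\phi_j,\qquad Z_j=\sum_{n\in\Z}\phi_{j+nN}'\quad(1\le j\le N).
\]
Then $c\Phi-\Phi^2-L\Phi=-E$. Since $\varphi_i\in W^{k,1}(\R)$ for all $k$, the sums $\sum_j|\phi_j^{(k)}|$ are bounded in $L^1\cap L^\infty$, and
\[
\sum_{j:\,|x-\xi_j|\ge D/4}|\phi_j^{(k)}(x)|=o(1)\qquad\text{uniformly in }x .
\]
Now let $A=c-2\Phi-L$. It follows that $c-2\Phi$ has a positive lower bound, and that
\begin{equation}\label{eq:small}
0\le E\le o(1)\,\Phi,\qquad \|E\|_{H^1}+\|AZ_j\|=o(1),\qquad \langle Z_i,Z_j\rangle=\delta_{ij}\|\varphi_{\sigma_j}'\|_{L^2(\R)}^2+o(1).
\end{equation}
Here we used that $E'$, $AZ_j=-2\sum_n(\Phi-\phi_{j+nN})\phi_{j+nN}'$, and $Z_iZ_j$ for $i\ne j$, are sums of products of different bumps and their derivatives. Let $\Pi$ be the orthogonal projection onto $Z^\perp=\{Z_1,\dots,Z_N\}^\perp$.

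\begin{lem}\label{lem:lin}
For large $D$, the operator $\Pi A$ is invertible on $Z^\perp$, and its inverse is uniformly bounded in both $L^2$ and $H^1$.
\end{lem}

\begin{proof}
Choose a partition of unity $(\chi_j)_{j\in\Z}$ on $\R$ with $\chi_{j+N}=\chi_j(\cdot-P)$ and $|\chi_j'|\lesssim1/D$, such that $\chi_j$ is supported in $[\xi_{j-1}+\frac D4,\xi_{j+1}-\frac D4]$. Then $\chi_j=1$ on $[\xi_j-\frac D4,\xi_j+\frac D4]$. By Theorem \ref{thm:sol}, the Fredholm operator $A_j=c-2\phi_j-L$ on $L^2(\R)$ has kernel $\R\phi_j'$. Hence, for $f\in Z^\perp$,
\begin{equation}\label{eq:loc}
\|\chi_jf\|_{L^2(\R)}\lesssim\|A_j(\chi_jf)\|_{L^2(\R)}+\Bigl|\int_\R\chi_jf\phi_j'\Bigr| .
\end{equation}
Since $\int_\R f\phi_j'=\langle f,Z_j\rangle=0$, the last integral equals $-\int_\R(1-\chi_j)f\phi_j'=o(1)\|f\|$. Moreover,
\[
A_j(\chi_jf)=\chi_jAf+2(\Phi-\phi_j)\chi_jf-[L,\chi_j]f .
\]
The support of $\chi_j$ has length at most $2P$, and $\Phi-\phi_j=o(1)$ on it. By Minkowski's inequality,
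\[
\|[L,\chi_j]f\|_{L^2(\R)}\le\int_\R K(y)\,\|(\chi_j-\chi_j(\cdot+y))f\|_{L^2(\R)}\,dy\lesssim D^{-1}\|f\| .
\]
Summing \eqref{eq:loc} over $j=1,\dots,N$ gives $\|f\|\lesssim\|Af\|+o(1)\|f\|$. By \eqref{eq:small}, $Af-\Pi Af$ is a combination of the $Z_j$ with coefficients $o(1)\|f\|$. Hence $\|f\|\lesssim\|\Pi Af\|$, and the self-adjoint operator $\Pi A$ is invertible on $Z^\perp$.

If $\Pi Af\in H^1$, the identity $(c-2\Phi)f=Lf+Af$ shows by iteration that $f\in H^1$. Differentiate this identity and use $\|Lf'\|\le\e\|f'\|+C_\e\|f\|$, which holds because $m$ tends to zero. This gives the $H^1$ bound.
\end{proof}

\subsection{The reduced problem}

\begin{proof}[Proof of Theorem \ref{thm:glue}]
The function $\Phi+w$ is a solution if and only if $Aw=E+w^2$. By Lemma \ref{lem:lin}, \eqref{eq:small} and the contraction principle, for large $D$ there is a unique small $w=w(\xi)\in H^1\cap Z^\perp$ such that
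\begin{equation}\label{eq:proj}
Aw-E-w^2=\sum_{i=1}^N\mu_iZ_i
\end{equation}
for some $\mu_i\in\R$. By the implicit function theorem, it is of class $C^1$ in $\xi$. It satisfies $\|w\|_{H^1}\lesssim\|E\|_{H^1}=o(1)$. The $L^2$ estimate of Lemma \ref{lem:lin} then gives $\|w\|\lesssim\|E\|$.

Define
\[
J(\phi)=\int\Bigl(\tfrac12\phi(c-L)\phi-\tfrac13\phi^3\Bigr),\qquad \mathcal J(\xi)=J(\Phi+w).
\]
The left-hand side of \eqref{eq:proj} is the gradient of $J$ at $\Phi+w$. Since $\partial_{\xi_j}\Phi=-Z_j$ and $\langle Z_i,w\rangle=0$,
\[
\partial_{\xi_j}\mathcal J=-\sum_{i=1}^N\mu_i\bigl(\langle Z_i,Z_j\rangle+\langle\partial_{\xi_j}Z_i,w\rangle\bigr).
\]
The matrix in parentheses is invertible for large $D$. So every interior critical point of $\mathcal J$ has $\mu_1=\dots=\mu_N=0$ and yields a solution.

To find one, let
\[
\mathcal I(\xi)=\int E\Phi,\qquad S=\sum_{i\neq j}\phi_i^2\phi_j,\qquad J_0=\frac16\sum_{j=1}^N\int_\R\varphi_{\sigma_j}^3 .
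\]
From $(c-L)\Phi=\Phi^2-E$ and $\Phi^3=\sum_j\phi_j^3+S+E\Phi$, we get
\[
J(\Phi)=J_0+\tfrac16\int S-\tfrac13\mathcal I .
\]
Here $0\le2S\le E\Phi$. Also, $\mathcal J-J(\Phi)=O(\|E\|^2)=o(1)\,\mathcal I$ by \eqref{eq:small}. We can thus fix $D$ so large that
\begin{equation}\label{eq:energy}
J_0-\tfrac12\mathcal I\le\mathcal J\le J_0-\tfrac15\mathcal I\qquad\text{on }\Xi,\text{ for all }P>ND .
\end{equation}

The function $\mathcal J$ is translation invariant, and $\Xi$ is compact modulo translations. Let $\xi$ be a maximizer. At the equidistant configuration, $\mathcal I$ tends to zero as $P\to\infty$, by \eqref{eq:small} with $P/N$ in place of $D$. Hence \eqref{eq:energy} gives $\mathcal I(\xi)\to0$. On the other hand,
\[
\mathcal I(\xi)\ge\int S\ge\int_\R\phi_j^2\phi_{j+1},
\]
and the last integral is a positive continuous function of $\xi_{j+1}-\xi_j$ that does not depend on $P$. So all distances $\xi_{j+1}-\xi_j$ tend to infinity.

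For large $P$, the maximizer is therefore interior, and $\phi=\Phi+w$ is a solution. Moreover, $\|w\|_\infty\lesssim\|E\|_{H^1}\to0$. Thus $\phi<\frac c2$, and $\phi$ is smooth by Lemma \ref{lem:reg}. Finally, $\phi=\sum_{n\ge0}c^{-n-1}L^n\phi^2>0$.
\end{proof}

\begin{proof}[Proof of the Main Theorem, part \emph{(II)}]
For $n\ge1$, apply Theorem \ref{thm:glue} with $N=n+2$ to the sequence that repeats the word
\[
\underbrace{1\,\cdots\,1}_{n}\,2\,3 .
\]
Let $t=\frac12\min_i\varphi_i(0)$, and choose $R$ such that $\varphi_i(R)<\frac t2$ for all $i$. For large $P$, the set $\{\phi\ge t\}$ is the union of the nonempty compact sets
\[
C_j=\{\phi\ge t\}\cap[\xi_j-R,\xi_j+R],
\]
and their mutual distances exceed $2R$. Two points of $\{\phi\ge t\}$ thus lie in the same $C_j$ exactly when their distance is at most $2R$. Since $\max_{C_j}\phi\to\varphi_{\sigma_j}(0)$ and the three heights are different, this maximum determines $\sigma_j$ for large $P$.

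Consequently, an isometry of $\R$ that leaves $\phi$ invariant permutes the sets $C_j$ and preserves their letters. A reflection would reverse their order. This is impossible, because every letter $2$ is followed by a $3$ and preceded by a $1$. So $\phi$ is not symmetric.

A translation that preserves $\phi$ shifts the indices by a multiple of $N$. As $C_{j+N}=C_j+P$, it is a translation by a multiple of $P$, and so $P$ is the minimal period. Different values of $n$ give different sequences of letters, even up to shift and reversal. Any prescribed number of values of $n$ is admissible once $P$ is large, which proves the last assertion.
\end{proof}

\end{document}
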